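# First integrals and small forces for the Vlasov equation on the circle

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Vlasov equation on the circle, with no external potential and with an arbitrary smooth, even, nonconstant interaction. We prove that every first integral which is Lipschitz for the Wasserstein distance is determined by the energy, the momentum and the potential well of the state. It follows that a large system of particles can be driven from one macroscopic state to another by forces of arbitrarily small total impulse if and only if these three data agree.

## Introduction

Let $N$ particles move on $S^1=\mathbf R/2\pi\mathbf Z$ according to
$$\ddot x_i=-\frac1N\sum_{j=1}^NW'(x_i-x_j)+a_i(t), \tag{$ODE_N$}$$
where the $a_i$ are external forces. Our only hypotheses are the following.

- $W\in C^\infty(S^1)$ is even.
- $W$ is not constant.

Let $\mathcal P$ be the space of probability measures on $S^1\times\mathbf R$ with finite second moment, endowed with the 2-Wasserstein distance $d$. To a state $z=(x_i,v_i)_{i\le N}$ we associate the measure $\nu_z=\frac1N\sum\delta_{(x_i,v_i)}$. When $a=0$, this measure solves the Vlasov equation
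$$\partial_t\mu+v\,\partial_x\mu-(W'*\rho)\,\partial_v\mu=0,$$
where $\rho$ is the $x$-marginal of $\mu$. The equation defines a flow $\Phi_t$ on $\mathcal P$. Dobrushin's argument [6] gives $d(\Phi_t\mu,\Phi_t\mu')\le e^{C|t|}d(\mu,\mu')$. The flow preserves the momentum and the energy,
$$P(\mu)=\int v\,d\mu,\qquad H(\mu)=\int\frac{v^2}2\,d\mu+\mathcal W(\rho),\qquad \mathcal W(\rho)=\frac12\iint W(x-x')\,d\rho\,d\rho .$$

We ask whether there is any other macroscopic conservation law. This is the mean field form of the problem of Poincaré and Fermi [9]. The classical results (see [2]) concern smooth integrals and invariant hypersurfaces of nearly integrable systems with a fixed number of degrees of freedom. The Casimirs $\int C(f)\,dx\,dv$ do not answer the question, because they are not continuous for $d$ and are not defined on the measures $\nu_z$. A dual question asks which states can be joined by arbitrarily small forces; for the Euler equation it was studied by Shnirelman [14].

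On the circle there are reasons to suspect that further integrals exist. Stable homogeneous states are subject to Landau damping [13], and the particle system stays near them for long times [5]. Moreover, the two-body collision operator of kinetic theory vanishes on homogeneous states in dimension one. Their relaxation is attributed to three-body effects, which have been computed formally [10]. Finally, when $W$ is a Dirac mass the equation is Benney's system, which has infinitely many conservation laws [15].

**Definition.** A *first integral* is a function $F\colon\mathcal P\to\mathbf R$ such that $F\circ\Phi_t=F$ for all $t$.

**Definition.** We write $\mu_0\sim\mu_1$ if the two measures have the same energy $E$ and the same momentum $p$, and their $x$-marginals lie in the same connected component of the compact set $\{\rho:\mathcal W(\rho)\le E-p^2/2\}$.

The last condition is automatic if $E-p^2/2\ge\max\mathcal W$, or if $\mathcal W$ is convex. It is also automatic for the Hamiltonian mean field model $W=\pm\cos x$ of [1].

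**Theorem 1.** *Let $F$ be a first integral which is Lipschitz on bounded subsets of $\mathcal P$. If $\mu_0\sim\mu_1$, then $F(\mu_0)=F(\mu_1)$.*

**Theorem 2.** *For $\mu_0,\mu_1\in\mathcal P$ the following are equivalent.*

*1) $\mu_0\sim\mu_1$.*

*2) For every $\delta>0$ there is $T>0$ with the following property. Let $z^N_0,z^N_1$ be states of $N$ particles with $\nu_{z^N_0}\to\mu_0$ and $\nu_{z^N_1}\to\mu_1$. Then, for $N$ large, $(ODE_N)$ has a solution on $[0,T]$ going from $z_0^N$ to a relabeling of $z_1^N$, with smooth forces satisfying*
$$\int_0^T\Big(\frac1N\sum_{i=1}^N|a_i(t)|^2\Big)^{1/2}dt<\delta .$$

We need no smallness, genericity or analyticity of $W$, and no stability of the states. To our knowledge, neither statement was known on the circle for any nonconstant $W$. We do not prove that one can take $a=0$ after a small change of the endpoints, which would be the quasi-ergodic hypothesis. Nor do we treat first integrals which are merely continuous.

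The proof runs as follows. To a finite system of particles we add two fast beams of negligible mass and energy, moving in opposite directions. A wave on a beam is phase mixed both in the past and in the future, as in [4], so that $F$ hardly sees it. When waves on the two beams come into phase together, a three-body resonance kicks the slow particles. We combine these kicks in the way scattering maps are combined in Arnold diffusion [12], choosing them so that the recoil of the beams cancels.

Section 1 fixes the notation and section 2 computes one kick. The two theorems are proven in sections 3 and 4.

## §1. Notation and preliminaries

Subtracting a constant, we write $W=\sum_{n\ne0}w_ne^{inx}$, with $w_n=w_{-n}$ real. We call $U$ the primitive of $W$ with mean zero. Let $k\ge1$ be the largest integer at which $|w_n|$ is maximal. Then $|w_{2k}|<|w_k|$, and thus
$$\gamma:=-\tfrac12w_k(w_k-w_{2k})\neq0. \tag{1.1}$$

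As in [11], we represent a measure $\mu$ as the law of a map $\zeta=(x,v)\colon I\to S^1\times\mathbf R$, where $I=[0,1]$.

A *functional* is a finite sum of expressions $A(\mu)=\int a\,d\mu^{\otimes n}$ with smooth kernels; the $n$ arguments of a kernel are its *legs*. The first variation $A'[\mu](x,v)$ is obtained by placing one leg at $(x,v)$, integrating the others, and summing over the legs. We set
$$X_A(\zeta)=(\partial_vA'[\mu],-\partial_xA'[\mu])\circ\zeta,\qquad \{A,B\}=\int(\partial_xA'\,\partial_vB'-\partial_vA'\,\partial_xB')\,d\mu .$$
The Vlasov equation is then $\dot\zeta=X_H(\zeta)$.

When $\zeta$ takes finitely many values, this is ordinary Hamiltonian mechanics. The usual formulas for canonical changes of variables and for Lie series hold, with the same proofs, for all bounded $\zeta$. The flow of $X_A$ acts on laws. By Gronwall's lemma its differential is bounded by $e^{C|t|}$ both on $L^2(I)$ and on $L^\infty(I)$, where $C$ is controlled by the second derivatives of the kernels.

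Until the end of section 3, $F$ is as in theorem 1.

**Lemma 1.1.** *Let $\zeta_t$ be a $C^1$ curve in $L^2(I)$ with laws $\mu_t$, and let $\dot\zeta_t=X_H(\zeta_t)+r_t$. If $F$ is $L$-Lipschitz on a neighbourhood of the $\mu_t$, then*
$$|F(\mu_{t_1})-F(\mu_{t_0})|\le L\int_{t_0}^{t_1}\|r_t\|_{L^2}\,dt .$$

**Proof.** The function $t\mapsto F(\mu_t)$ is Lipschitz. By invariance,
$$|F(\mu_{t+s})-F(\mu_t)|=|F(\mu_{t+s})-F(\Phi_s\mu_t)|\le L|s|\,\|r_t\|_{L^2}+o(s).\qquad\blacksquare$$

We denote by $\varphi^t$ the flow of $(ODE_N)$ with $a=0$. It is Hamiltonian for $\Omega=\frac1N\sum dx_i\wedge dv_i$. We set
$$S_0(z)=\frac1N\sum_je^{2ikx_j},\qquad S_1(z)=\frac1N\sum_jv_je^{2ikx_j}.$$
For $c\in\mathbf C$, we call $Y_c$ the Hamiltonian vector field of $\mathrm{Re}(c\bar S_0)$. Its $x$-components vanish, and its $v_j$-component is $-\partial_{x_j}\mathrm{Re}(ce^{-2ikx_j})$.

## §2. Fast beams

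We fix $N$, a compact set of states $z$, and a number $R$ much larger than the speeds allowed by the energy on this set. Let $h>0$ be small, and let
$$B=\Big\{u\in\mathbf R:\ 1<|u|<1+\frac1{2k}\Big\}.$$
A particle is *slow* if $|v|<R$, and *fast* if $u:=hv\in B$. We use the coordinates $(x,v)$ for slow particles and $(y,u)$ for fast ones. In these coordinates, all our measures will be supported in a fixed compact subset of the two regions. The constants in $O(\cdot)$ depend neither on $h$ nor on $z$ in our compact set.

**Definitions.** We consider functionals in which each leg is integrated either on the slow or on the fast region. Such a functional has *order* $m$ if its kernels, and each of their derivatives in the coordinates above, are $O(h^m)$ on compact sets.

A fast leg is *oscillating* if the kernel has mean zero in its position. Subtracting averages, we split each kernel into pieces in which every fast leg is either oscillating, or has a position on which the piece does not depend. A piece has *type* 0, 1 or 2 if it has no oscillating leg, exactly one, or at least two, respectively.

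Orders add under the Poisson bracket. The part of a bracket which comes from a fast leg gains one more order, since there $\partial_v=h\partial_u$.

We write $H=K+W_{ss}+W_{sf}+W_{ff}$, where $K$ is the kinetic energy and the subscripts tell which particles interact. We call $a(y,y',x)$ the part of
$$-\big[W'(y-y')+\tfrac12W'(y'-x)\big]\,U(y-x) \tag{2.1}$$
which has mean zero both in $y$ and in $y'$. It is invariant under simultaneous translation of its three arguments. Its coefficient on $e^{ik(y+y'-2x)}$ is
$$-\Big[(-ikw_k)\frac{w_{2k}}{2ik}+\frac12(ikw_k)\frac{w_k}{ik}\Big]=\gamma .$$

The next lemma is an averaging of fast angles, of the kind used in [3].

**Lemma 2.1.** *For $h$ small there is a canonical map $\Psi$ which acts on laws, moves every particle by $O(h)$ in position and velocity, and is 2-Lipschitz for $L^2$ and for $d$, such that*
$$H\circ\Psi=K+Z_0+Z_2+\mathcal R .$$
*Here:*

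*1) $Z_0$ has type 0, and $Z_0-W_{ss}$ has order 2.*

*2) $Z_2$ has type 2 and, up to terms of order 4,*
$$Z_2=W_{ff}+h^2\iiint\frac{a(y,y',x)}{(u-hv)^2}\,d\mu(y,u)\,d\mu(y',u')\,d\mu(x,v). \tag{2.2}$$

*3) $\|X_{\mathcal R}\|_{L^\infty}=O(h^{31})$.*

**Proof.** The map $\Psi$ will be a finite composition of time-one maps of functionals $\chi$ of order at least 1. We cut off their kernels outside a compact set slightly larger than the one we work on. The first and second derivatives of the kernels are then $O(h)$ everywhere, which gives the bounds on $\Psi$.

If $\chi$ has order $m\geq1$, the $j$-th term of the Lie series of $H$ has order at least $jm-1$. We truncate each series when its integral remainder has a vector field which is $O(h^{31})$. Later changes of variables preserve this bound.

We start with
$$\chi_1=\iint\frac{h\,U(y-x)}{u-hv}\,d\mu(y,u)\,d\mu(x,v),$$
which satisfies $\{K,\chi_1\}=-W_{sf}$. The kernel of $\chi_1$ depends on the velocities only through $u$ and $hv$, and so do the kernels of its brackets with the potential energy. Hence every velocity derivative gains a factor $h$. The new Hamiltonian is therefore
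$$K+W_{ss}+W_{ff}+Q,\qquad Q=\{W_{ss}+W_{ff}+\tfrac12W_{sf},\chi_1\}+\text{(order 4)},$$
and $Q$ has order 2.

Only two terms of this bracket have two fast legs: $\{W_{ff},\chi_1\}$, and the part of $\frac12\{W_{sf},\chi_1\}$ which comes from the slow leg. Their kernels add up to (2.1) multiplied by $h^2(u-hv)^{-2}$. Thus the part of type 2 is as in (2.2).

Suppose now that the part $Q_1$ of $Q$ of type 1 has order $m\ge2$. We apply $hu^{-1}\partial_y^{-1}$ to the oscillating leg of each of its kernels, and obtain a functional $\chi$ of type 1 and order $m+1$. Both $\{K,\chi\}+Q_1$ and $\{W_{ss},\chi\}$ have type 1 and order $m+1$. The bracket $\{W_{ff},\chi\}$ comes from fast legs, so it has order $m+2$. All the other new terms of the Lie series have order at least $m+3$.

After this step, the part of type 1 has order $m+1$, and the other parts have changed by terms of order at least 4. We repeat until $m=31$, and move the remaining part of type 1 into $\mathcal R$. $\blacksquare$

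We set $\tilde F=F\circ\Psi$. The *defect* of a curve $\zeta_t$ is $r_t=\dot\zeta_t-X_{K+Z_0+Z_2}(\zeta_t)$. Lemma 1.1, applied to $\Psi(\zeta_t)$, shows that for curves of bounded energy
$$|\tilde F(\mu_{t_1})-\tilde F(\mu_{t_0})|\le C\int_{t_0}^{t_1}\big(\|r_t\|_{L^2}+h^{31}\big)\,dt . \tag{2.3}$$

**Definitions.** From now on the beams have total mass
$$\epsilon=h^3 .$$
Their energy is $O(h)$. Note that an error on the fast particles is multiplied by $\sqrt\epsilon=h^{3/2}$ when it is measured in $L^2$ or with $d$.

A *profile* is a probability density $G(\eta,u)$ on $S^1\times B$, supported in a fixed compact set and bounded in $C^\infty$ uniformly in $h$. Its *marginal* is $g(u)=\int G\,d\eta$. Given a function $\Theta(u)$, we set
$$\mu(z,G,\Theta)=(1-\epsilon)\nu_z+\epsilon\,\big[(\eta,u)\mapsto(\eta+\Theta(u),u/h)\big]_\sharp G .$$
We write $\langle\tau\rangle=1+|\tau|$.

**Lemma 2.2.** *Let $\Theta=\tau u+O(h^4|\tau|)$ in $C^\infty$, and let $\mu=\mu(z,G,\Theta)$. Then, for every $n$, the function $Z_2'[\mu]$ and each of its derivatives are*
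$$O(\epsilon\langle\tau\rangle^{-n})\ \text{ on the fast region},\qquad O(\epsilon^2h^2\langle\tau\rangle^{-n})\ \text{ on the slow region}.$$
*If $z$ changes by $O(\varrho)$ and $G$ by $O(\varrho)$ in $C^\infty$, the change of $Z_2'[\mu]$ satisfies the same bounds multiplied by $\varrho$.*

**Proof.** Let $f(y,u)$ be smooth, with mean zero in $y$. Then
$$\iint f(\eta+\Theta,u)\,G\,d\eta\,du=\sum_{l\ne0}\int f_l(u)\,G_l(u)\,e^{il\Theta(u)}du,\qquad G_l=\int Ge^{il\eta}d\eta .$$
Repeated integration by parts in $u$ shows that this is $O(\langle\tau\rangle^{-n})$. Hence every oscillating leg which is integrated gives a factor $\epsilon\langle\tau\rangle^{-n}$.

At a fast point, at least one oscillating leg is integrated. At a slow point at least two are, and $W_{ff}$ does not contribute. The last assertion follows by multilinearity. $\blacksquare$

We now describe the flow of $K+Z_0$. Since $Z_0$ does not depend on the fast positions, every fast particle keeps its value of $u$, and the marginal $g$ is constant. The slow particles follow a flow $\varphi^t_g$. Its vector field $X_g$ differs from that of $\varphi^t$ by $O(h^2)$ in $C^\infty$. By conservation of $K+Z_0$, these particles remain slow for all times. The fast positions satisfy $\dot y=u/h+\omega(z,g,u)$, with $\omega=O(h^3)$ in $C^\infty$. Since $g$ enters only through terms of order 2, and with the weight $\epsilon$,
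$$X_g-X_{g'}=O(h^5\|g-g'\|_\infty),\qquad \omega(z,g,\cdot)-\omega(z,g',\cdot)=O(h^6\|g-g'\|_\infty). \tag{2.4}$$
Thus the orbit of $\mu(z,G,0)$, which we call the *free motion* of $(z,G)$, is
$$\mu^0_t=\mu(\varphi^t_gz,G,\Theta_t),\qquad \Theta_t(u)=\frac{tu}h+\int_0^t\omega(\varphi^s_gz,g,u)\,ds .$$
Lemma 2.2 applies to it with $\tau=t/h$. We define
$$F_h(z,g)=\tilde F\big(\mu(z,g/2\pi,0)\big).$$

The next lemma says that waves which are out of phase can be created or erased almost for free.

**Lemma 2.3.** *Let $G$ be a profile with marginal $g$, and let $\mu^0_t$ be the free motion of $(z,G)$. Then*

*1) $F_h(\varphi_g^tz,g)=F_h(z,g)+O(h^{11})$ for $|t|\le h^{-20}$;*

*2) $\tilde F(\mu^0_{\pm1})=F_h(z,g)+O(h^{11})$.*

**Proof.** The defect of a free motion is $-X_{Z_2}$. It vanishes if the profile does not depend on $\eta$, so that point 1) follows from (2.3).

Let $t=\pm h^{-20}$. By lemma 2.2 and (2.3),
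$$\tilde F(\mu_t^0)=\tilde F(\mu^0_{\pm1})+O(h^{11}).$$
We write $G-g/2\pi=\partial_\eta\Gamma$, with $\Gamma$ periodic in $\eta$, compactly supported and bounded in $C^\infty$. Then
$$(\partial_\eta\Gamma)(y-\Theta_t,u)=\frac{1}{\partial_u\Theta_t}\Big[(\partial_u\Gamma)(y-\Theta_t,u)-\frac d{du}\Gamma(y-\Theta_t,u)\Big].$$
Both $1/\partial_u\Theta_t$ and its derivative are $O(h/|t|)$.

Let $f(y,v)$ be 1-Lipschitz. After subtracting a constant, $f$ and $\partial_uf$ are $O(1/h)$ on the fast region. One integration by parts in $u$ now shows that the 1-Wasserstein distance between $\mu^0_t$ and $\mu(\varphi_g^tz,g/2\pi,0)$ is $O(\epsilon/|t|)$. The supports have diameter $O(1/h)$. Hence the square of the distance $d$ is $O(\epsilon/h|t|)=O(h^{22})$. Point 2) now follows from point 1). $\blacksquare$

**Definitions.** We fix an even probability density $g_*\in C_0^\infty(B)$, and a nondegenerate closed interval $J\subset B\cap(0,+\infty)$ on which $g_*>0$. We also fix an even, real, smooth function $b\not\equiv0$, supported in $J\cup-J$, with $4|b|\le g_*$.

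A marginal $g$ is *admissible* if $g-g_*$ is supported in $J\cup-J$, has integral zero on each of the two intervals, and is $O(h^7)$ in $C^\infty$.

Admissible marginals are bounded from below on $\pm J$. Therefore the monotone rearrangement between two of them moves $u$ by $O(\|g-g'\|_\infty)$. Since $\sqrt\epsilon/h=h^{1/2}$, we get
$$|F_h(z,g)-F_h(z',g')|\le C|z-z'|+Ch^{1/2}\|g-g'\|_\infty . \tag{2.5}$$
Moving the whole mass of the beams onto $\nu_z$, we also get
$$F_h(z,g_*)=F(\nu_z)+O(h^{1/2}). \tag{2.6}$$

**Proposition 2.4.** *There are a real constant $\kappa\ne0$ and smooth complex functions $e_0(u)$, $e_1(u)$, depending only on $W$ and $b$, with the following property. If $g$ is admissible and $|c|\le1$, there is an admissible $g'$ such that*
$$g'=g+h^7\,\mathrm{Re}\big[c\,\bar S_0(z)\,e_0+h\,c\,\bar S_1(z)\,e_1\big]+O(h^{10}), \tag{2.7}$$
$$F_h\big(z+\kappa h^9Y_c(z),g'\big)=F_h(z,g)+O(h^{19/2}). \tag{2.8}$$

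**Proof.** Let $\alpha(u)=c$ for $u>0$ and $\alpha(u)=1$ for $u<0$, so that $\alpha(u)\alpha(-u)=c$. We consider the profile
$$G=\frac1{2\pi}\big(g+b\bar\alpha e^{ik\eta}+b\alpha e^{-ik\eta}\big).$$
It is nonnegative for $h$ small, and $\int Ge^{ik\eta}d\eta=b\alpha$. Let $\mu^0_t$ be the free motion of $(z,G)$. We put
$$z^0_t=\varphi^t_gz,\qquad \tau=t/h,\qquad p_t=Z_2'[\mu_t^0].$$

**Step 1.** We build a curve $\mu_t$, $|t|\le1$, which starts at $\mu^0_{-1}$ and has a small defect.

Let $f_t$ be the vector $(\partial_vp_t,-\partial_xp_t)$ evaluated at the $N$ particles of $z^0_t$. We move the slow particles by $\dot z_t=X_g(z_t)+f_t$. By lemma 2.2, $f_t=O(h^8\langle\tau\rangle^{-n})$, and thus $z_t-z_t^0=O(h^9)$. Since $D\varphi_g^{-t}=\mathrm{Id}+O(h|\tau|)$, we have
$$\varphi_g^{-1}(z_1)=z+\int_{-1}^1f_t\,dt+O(h^{10}). \tag{2.9}$$

We move the fast particles with the one-particle Hamiltonian $(K+Z_0+Z_2)'[\mu_t^0]$. In the coordinates $\eta=y-\Theta_t(u)$ and $u$, their equations are
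$$\dot\eta=\partial_uq_t,\qquad\dot u=-\partial_\eta q_t,\qquad q_t(\eta,u)=h\,p_t(\eta+\Theta_t(u),u).$$
By lemma 2.2, $q_t=O(h^4\langle\tau\rangle^{-n})$ in $C^\infty$. Let $\psi_t$ be the flow of this system from time $-1$ to time $t$. It preserves area and satisfies, in $C^\infty$,
$$\psi_t=\mathrm{id}+O(h^5),\qquad\psi_1=\mathrm{id}+(\partial_u,-\partial_\eta)\int_{-1}^1q_t\,dt+O(h^{10}). \tag{2.10}$$

We have obtained the curve $\mu_t=\mu(z_t,G\circ\psi_t^{-1},\Theta_t)$. Its profile differs from $G$ by $O(h^5)$ in $C^\infty$. We estimate its defect by (2.4) and by the last assertion of lemma 2.2.

- On the slow particles, the defect is $O(h^{10})$.
- On the fast particles, it is $O(h^{11}+h^8\langle\tau\rangle^{-n})$, whose time integral is $O(h^9)$.

The second contribution has the weight $h^{3/2}$. By (2.3) and lemma 2.3,
$$\tilde F(\mu_1)=F_h(z,g)+O(h^{10}). \tag{2.11}$$

**Step 2.** We compute the integral in (2.9). Up to an error $O(h^{10})$ we can use (2.2), drop $hv$ from its denominator, replace $z^0_t$ by $z$ and $\Theta_t$ by $\tau u$, and integrate over all $\tau\in\mathbf R$. The rapid decay in $\tau$, proven as in lemma 2.2, justifies each of these changes.

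The $x$-components of the integral are then zero. The $v_j$-component is $-h^9\Lambda'(x_j)$, where
$$\Lambda(x)=\int_{\mathbf R}d\tau\int\frac{a(\eta+\tau u,\eta'+\tau u',x)}{u^2}\,G(\eta,u)\,G(\eta',u')\,d\eta\,du\,d\eta'\,du' .$$
Only the modes $\pm k$ in $y$ and $y'$ contribute. The modes $\pm(k,-k)$ do not depend on $x$, by translation invariance. For the modes $\pm(k,k)$, the integral in $\tau$ gives $\frac{2\pi}k\delta(u+u')$. Therefore
$$\Lambda(x)=\text{const}+\kappa\,\mathrm{Re}(ce^{-2ikx}),\qquad\kappa=\frac{4\pi\gamma}k\int_B\frac{b^2}{u^2}\,du .$$
By (1.1), $\kappa\ne0$. Setting $z'=z+\kappa h^9Y_c(z)$, we get
$$z_1=\varphi^1_g(z')+O(h^{10}). \tag{2.12}$$

**Step 3.** We compute $\int q_t\,dt=h^2\int p_t(\eta+\Theta_t,u)\,d\tau$, up to $O(h^9)$ in $C^\infty$. We may therefore change the last integrand by $O(\epsilon h^4\langle\tau\rangle^{-n})$. This allows us to use (2.2) and to replace $\Theta_t$ by $\tau u$. In the triple integral of (2.2), it also allows us to replace $z^0_t$ by $(x_j+h\tau v_j,v_j)_j$, and the mass $1-\epsilon$ by 1. We are left with
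$$h^5\int_{\mathbf R}d\tau\int\mathcal B(\eta+\tau u,u;\eta'+\tau u',u')\,G(\eta',u')\,d\eta'\,du',$$
where
$$\mathcal B(y,u;y',u')=W(y-y')+\frac{h^2}N\sum_j\Big[\frac{a(y,y',x_j+h\tau v_j)}{(u-hv_j)^2}+\frac{a(y',y,x_j+h\tau v_j)}{(u'-hv_j)^2}\Big].$$
Within the same error, we replace the square bracket by its Taylor polynomial of degree one in $h$. The kernel is then affine in $\tau$.

We consider its mode $e^{i(ny+ly')}$, where $n\neq0$. Only $l=\pm k$ contributes, and the integral in $\tau$ is concentrated on $nu+lu'=0$. Since $u,u'\in B$, this forces $|n|=k$. Up to complex conjugation, two cases remain.

If $(n,l)=(k,-k)$, then $u'=u$. The Fourier coefficient does not depend on $\tau$, by translation invariance. It is real at $u'=u$, because $\mathcal B$ is real and symmetric in its two legs.

If $(n,l)=(k,k)$, then $u'=-u$. The coefficient is
$$h^2\gamma\Big[(u^{-2}+u'^{-2})\,(\bar S_0-2ikh\tau\bar S_1)+2h\,(u^{-3}+u'^{-3})\,\bar S_1\Big],$$
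with $S_0$ and $S_1$ evaluated at $z$.

We conclude that $\int q_t\,dt=q+O(h^9)$, with
$$q=2h^5\,\mathrm{Re}\Big(e^{ik\eta}\big[\bar\alpha(u)\,b(u)\,D(u)+h^2\alpha(-u)\big(\bar S_0\,d_0(u)+h\bar S_1\,d_1(u)\big)\big]\Big).$$
Here $D$ is real and bounded in $C^\infty$. The functions $d_0$ and $d_1$ are smooth, are supported in $J\cup-J$, and depend only on $W$ and $b$.

**Step 4.** Let $\psi$ be the time-one map of the Hamiltonian $q$. Let $G'=G\circ\psi^{-1}$, and let $g'$ be its marginal. Since $q=O(h^5)$,
$$g'=g+\partial_u\int G\,\partial_\eta q\,d\eta+O(h^{10})$$
in $C^\infty$. The term containing $D$ contributes nothing to the integral, because $ik|\alpha|^2b^2D$ is purely imaginary. Thus
$$\int G\,\partial_\eta q\,d\eta=2h^7\,\mathrm{Re}\big[ikbc\,(\bar S_0d_0+h\bar S_1d_1)\big].$$
This is (2.7), with $e_j=2ik\,(bd_j)'$. The map $\psi$ preserves the two sets $S^1\times(\pm J)$ and is the identity outside them. Hence $g'$ is admissible.

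Finally, we compare $\mu_1$ with the free motion of $(z',G')$ at time 1. By (2.12) and (2.4), the slow particles differ by $O(h^{10})$, and so do the two functions $\Theta_1$. By (2.10) and step 3, $\psi_1-\psi=O(h^9)$. Therefore the positions and the velocities of corresponding fast particles differ by $O(h^8)$. The two measures are thus at distance
$$O(h^{10}+h^{3/2}h^8)=O(h^{19/2}).$$
Formula (2.8) follows from (2.11) and from lemma 2.3, applied to $(z',G')$. $\blacksquare$

## §3. Proof of theorem 1

The kick of proposition 2.4 has size $h^9$. By (2.5), undoing the recoil (2.7) could cost as much as $h^{15/2}$. We shall therefore combine several kicks whose recoils cancel. In this section $N\ge3$, and we write $H(z)$, $P(z)$ for $H(\nu_z)$, $P(\nu_z)$.

**Lemma 3.1.** *There is an open set $\mathcal O\subset(S^1\times\mathbf R)^N$, of full measure, with the following property. For each point of $\mathcal O$ there are a neighbourhood, times $t_1,\dots,t_r\in[0,1]$ and $C>0$ such that, if $z$ is in the neighbourhood and $dH(z)X=dP(z)X=0$, then the system*
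$$\sum_j(D\varphi^{t_j}(z))^{-1}Y_{c_j}(\varphi^{t_j}z)=X,\qquad\sum_jc_j\bar S_0(\varphi^{t_j}z)=\sum_jc_j\bar S_1(\varphi^{t_j}z)=0 \tag{3.1}$$
*has a solution with $|c_j|\le C|X|$.*

**Proof.** To $(\xi,\lambda_0,\lambda_1)\in\mathbf R^{2N}\times\mathbf C^2$ we associate the function
$$\ell(t)=d(S_0\circ\varphi^t)(z)\,\xi+\lambda_0S_0(\varphi^tz)+\lambda_1S_1(\varphi^tz).$$
It vanishes identically on the real plane $\Pi_z$ spanned by $(X_P,-2ik,0)$ and $(X_H,0,-2ik)$. We let $\mathcal O$ be the set of the $z$ for which the real linear map
$$(\xi,\lambda_0,\lambda_1)\mapsto\big(\ell(0),\ell'(0),\dots,\ell^{(2N-1)}(0)\big) \tag{3.2}$$
has kernel exactly $\Pi_z$. This is the condition of maximal rank, so $\mathcal O$ is open.

We first check the condition when $W=0$ and the $v_j$ are distinct. Writing $\xi=(\xi_j,\xi'_j)_j$, we have
$$\ell(t)=\frac1N\sum_je^{2ik(x_j+tv_j)}\big[2ik(\xi_j+t\xi_j')+\lambda_0+\lambda_1v_j\big].$$
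This function solves a linear differential equation of order $2N$. Hence, if (3.2) vanishes, then $\ell\equiv0$ and every square bracket vanishes. Taking real parts, we get $\mathrm{Re}\,\lambda_0=\mathrm{Re}\,\lambda_1=0$. The imaginary parts then determine $\xi$. Thus the kernel has dimension 2.

We return to our $W$. After rescaling time, the orbit of $(x,\beta v)$ becomes the orbit of $(x,v)$ for the interaction $W/\beta^2$. This rescaling does not change the rank of (3.2). It follows that $(x,\beta v)\in\mathcal O$ if the $v_j$ are distinct and $\beta$ is large.

For $x$ fixed, the entries of (3.2) are polynomials in $v$. We have just seen that one of the minors of order $2N+2$ is not the zero polynomial. By Fubini, $\mathcal O$ has full measure.

Given a point of $\mathcal O$, we choose finitely many times $t_j\in[0,1]$ such that the equations $\ell(t_j)=0$ define $\Pi_z$. This remains true at nearby points. Let $(X,a_0,a_1)$ be the three sums in (3.1), seen as a real linear function of $(c_j)$. Since $\varphi^t$ is symplectic,
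$$\Omega(X,\xi)+\mathrm{Re}(a_0\bar\lambda_0)+\mathrm{Re}(a_1\bar\lambda_1)=\sum_j\mathrm{Re}\big(c_j\overline{\ell(t_j)}\big).$$
Hence the range of this linear function is the annihilator of $\Pi_z$. It contains $(X,0,0)$ whenever $dH\,X=dP\,X=0$. Since the rank is locally constant, the solutions can be bounded locally uniformly. $\blacksquare$

**Lemma 3.2.** *On the set where the velocities are not all equal, the function $f(z)=F(\nu_z)$ is locally constant on each level set of $(H,P)$.*

**Proof.** Let $X$ be a smooth local vector field with $dH\,X=dP\,X=0$. We work near a point of $\mathcal O$, and multiply $X$ by a small constant so that (3.1) has solutions with $|c_j|\le1$.

Starting from $(z,g_*)$, we perform the following three operations for $j=1,\dots,r$:

- we follow $\varphi^t_g$ for time $t_j$;
- we apply proposition 2.4 with $c=c_j$;
- we follow the flow of the new marginal for time $-t_j$.

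Let $(\hat z,\hat g)$ be the result. By lemma 2.3 and (2.8),
$$F_h(\hat z,\hat g)=F_h(z,g_*)+O(h^{19/2}).$$
All the marginals we meet are admissible. By (2.4), their flows differ from each other by $O(h^{12})$ for $|t|\le1$. They differ from $\varphi^t$ by $O(h^2)$ in $C^\infty$. Thus (3.1) and (2.7) give
$$\hat z=z+\kappa h^9X(z)+O(h^{11}),\qquad\hat g=g_*+O(h^9).$$
By (2.5),
$$F_h\big(z+\kappa h^9X(z),g_*\big)=F_h(z,g_*)+O(h^{19/2}).$$

We add up $O(h^{-9})$ such estimates along a short orbit of $X$. The variation of $F_h(\cdot,g_*)$ along this orbit is $O(h^{1/2})$. Letting $h\to0$ and using (2.6), we find that $f$ is constant along the orbits of $X$ in $\mathcal O$.

Now $f$ is locally Lipschitz and $\mathcal O$ has full measure, so $df\,X=0$ almost everywhere. By Fubini and continuity, $f$ is invariant under the whole local flow of $X$.

Where the velocities are not all equal, $dH$ and $dP$ are independent. There the fields $X$ span the tangent spaces of the level sets, and the lemma follows. $\blacksquare$

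**Proof of theorem 1.** Let $\mu_0\sim\mu_1$ have energy $E$, momentum $p$ and $x$-marginals $\rho_0,\rho_1$. We fix $\delta>0$ and set $e=E-p^2/2+\delta$.

We add to the velocity an independent variable equal to $\pm\sqrt{2\delta}$ with equal probabilities. This gives measures $\mu^\delta_0,\mu^\delta_1$ with energy $E+\delta$, with the same marginals and momentum as before, and with $d(\mu_i,\mu_i^\delta)\le\sqrt{2\delta}$.

We choose states $z_i^N$ with $\nu_{z_i^N}\to\mu_i^\delta$. Since the velocity variance of $\mu_i^\delta$ is positive, an affine change of the velocities tending to the identity gives $H(z_i^N)=E+\delta$ and $P(z^N_i)=p$.

The measures $\rho_0$ and $\rho_1$ lie in one component of the compact set $\{\mathcal W\le e-\delta\}$. Hence they are joined in it by a finite sequence with arbitrarily short steps. We approximate its terms by configurations of $N$ points. We join consecutive configurations, after relabeling, by moving the particles along shortest arcs. Since $\mathcal W$ is uniformly continuous, for $N$ large we obtain a path in
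$$\{x\in(S^1)^N:\mathcal W<e\}$$
from the positions of $z^N_0$ to those of a relabeling of $z_1^N$.

Over each point of this set, the velocities with momentum $p$ and energy $E+\delta$ form a sphere of positive radius and dimension $N-2\ge1$. These spheres are connected, and on them the velocities are not all equal. Thus the path lifts to a path in the level set, joining the two states. By lemma 3.2, $F(\nu_{z_0^N})=F(\nu_{z_1^N})$. We let first $N\to\infty$ and then $\delta\to0$. $\blacksquare$

## §4. Proof of theorem 2

We use the duality between Lipschitz first integrals and pseudo-orbits whose jumps have a small sum. It goes back to Easton [7], and was put in the language of Aubry-Mather theory by Fathi and Pageault [8].

**Definition.** A *chain* from $\mu$ to $\mu'$ is a finite sequence $(m_j,t_j)_{j=1}^n$ in $\mathcal P\times\mathbf R$. Its *cost* is
$$d(\mu,m_1)+\sum_{j<n}d(\Phi_{t_j}m_j,m_{j+1})+d(\Phi_{t_n}m_n,\mu').$$

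**Lemma 4.1.** *If $\mu_0\sim\mu_1$, there are chains from $\mu_0$ to $\mu_1$ of arbitrarily small cost, with all $t_j\ge2$.*

**Proof.** Let $F(\mu)$ be the infimum of the costs of the chains from $\mu_0$ to $\mu$. It is 1-Lipschitz, and $F(\mu_0)=0$. Appending $(\mu,t)$ to a chain shows that $F(\Phi_t\mu)\le F(\mu)$ for all real $t$. Thus $F$ is a first integral, and theorem 1 gives $F(\mu_1)=0$.

The flow $\varphi^t$ preserves Lebesgue measure, and the sublevels of its energy are compact. By Poincaré's recurrence theorem, the positively recurrent points of $\Phi_t$ are dense in $\mathcal P$. Given a chain, we replace each $m_j$ by a nearby recurrent point, and then add a large return time to $t_j$. The cost changes as little as we wish. $\blacksquare$

**Proof of theorem 2.** We begin with 1) $\Rightarrow$ 2). We write $\|\cdot\|$ for the Euclidean norm divided by $\sqrt N$.

Let $z,z'$ be two states with $d(\nu_z,\nu_{z'})=r$. After relabeling, and lifting the positions to $\mathbf R$, we have $\|z-z'\|=r$. Let $x(t)$ and $x'(t)$ be the unforced solutions through $z$ and $z'$ at time 0. For $|t|\le1$, their positions and velocities stay within $Cr$ of each other.

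Let $\theta$ be a fixed smooth function which passes from 0 to 1 inside $(0,1)$, or inside $(-1,0)$. Then $(1-\theta)x+\theta x'$ solves $(ODE_N)$ with a force supported in that interval, and $\|a(t)\|\le C_1r$. The constant $C_1$ depends only on $W$.

We take a chain as in lemma 4.1, of cost smaller than $\delta/C_1$, and we set $T=\sum t_j$. We replace each $m_j$ by the measure of a state of $N$ particles converging to it. By the continuity of $\Phi_{t_j}$, for $N$ large we obtain a chain from $\nu_{z^N_0}$ to $\nu_{z^N_1}$ whose cost is still smaller than $\delta/C_1$.

We smooth the first jump as above, in the unit interval which follows it. We smooth every other jump in the unit interval which precedes it. These intervals do not overlap, because $t_j\ge2$. The resulting solution satisfies 2).

We now prove 2) $\Rightarrow$ 1). Along a solution of $(ODE_N)$,
$$|\dot P|\le\|a\|,\qquad|\dot H|\le\|v\|\,\|a\|\le C(1+|H|)\,\|a\| .$$
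Thus $H$ and $P$ vary by $O(\delta)$ along the solutions given by 2). Letting $N\to\infty$ and $\delta\to0$, we see that $\mu_0$ and $\mu_1$ have the same energy $E$ and the same momentum $p$.

Since $\mathcal W\le H-P^2/2$, the same solutions show that, for every $\delta'>0$, the two marginals lie in one component of $\{\mathcal W\le E-p^2/2+\delta'\}$. These components are compact and connected, and they decrease as $\delta'\to0$. Their intersection is therefore connected, and $\mu_0\sim\mu_1$. $\blacksquare$
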